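# Hidden symmetries and the structure of complete hyperkähler four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for all complete hyperkähler four-manifolds, with no hypothesis on curvature, topology or symmetry. Such a manifold has a hidden symmetry, meaning a terminating chain for the Dunajski–Mason recursion operator, if and only if it is nonparabolic. If its $L^2$ curvature is infinite, then either it is a Gibbons–Hawking space with infinitely many centres, or it is of dihedral type and has a hidden symmetry of degree four.

## 1. Introduction

Let $(M,g,I_1,I_2,I_3)$ be a connected hyperkähler four-manifold. For a complex function $\phi=f+ih$ put
$$D_0\phi=\nabla f+I_1\nabla h,\qquad D_1\phi=I_2\nabla f+I_3\nabla h .$$
Both operators are complex linear into $(TM,I_1)$. The recursion operator of Dunajski and Mason [DM1] is formally $D_0^{-1}D_1$. By a **hidden symmetry of degree $\ell$** we mean functions $\phi_0,\dots,\phi_\ell$, not all constant, with
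$$D_0\phi_0=0,\qquad D_0\phi_{i+1}=D_1\phi_i,\qquad D_1\phi_\ell=0. \tag{1}$$
Equivalently, $Q(\lambda)=\sum\phi_i\lambda^i$ is a holomorphic section of $\mathcal O(\ell)$ on twistor space that is not pulled back from $\mathbb{CP}^1$. This is also the same as a non-parallel Killing spinor [DM1, §3.5]. Dunajski and Mason proposed the study of such metrics in [DM1, §6] and developed their local theory in [DM2]. We show that completeness and nonparabolicity force this structure.

**Previous results.** Complete hyperkähler four-manifolds of finite energy $\int|\mathrm{Rm}|^2$ are well understood. Following Kronheimer [Kr], Minerbe, and Chen–Chen [ChCh], Sun and Zhang [SZ] proved that the noncompact nonflat ones are ALE, ALF, ALG, ALG\*, ALH or ALH\*. Ozuch [Oz] recently showed that a complete Ricci-flat four-manifold has finite energy exactly when $b_2<\infty$. Li and Zhang [LZ] classified the asymptotic cones in that case.

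Examples of infinite energy were constructed by Anderson–Kronheimer–LeBrun [AKL] and Goto [Go]. Their asymptotic cones need not be unique or conical [Ha]. To my knowledge, the only previous classification allowing infinite energy assumes a tri-Hamiltonian circle action (Swann [Sw], extending Bielawski [Bi]).

Recall that $M$ is *nonparabolic* if it has a positive Green function.

**Theorem A.** *Let $M$ be a complete connected hyperkähler four-manifold. Exactly one of the following holds.*

* **(P)** *$M$ is parabolic, and its energy is bounded by a universal constant. Hence it is compact, flat, ALG, ALG\*, ALH or ALH\*.*
* **(E)** *$M$ has Euclidean volume growth and is ALE.*
* **(A)** *$M$ is nonparabolic, all its asymptotic cones are homeomorphic to $\mathbb R^3$, and it has a hidden symmetry of degree 2. It is a Gibbons–Hawking space:*
$$g=U\,|dx|^2+U^{-1}\theta^2,\qquad d\theta=*dU,\qquad U=c+\sum_{a\in\Sigma}\frac1{2|x-a|},$$
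*where $c\ge0$ and $\Sigma\subset\mathbb R^3$ is a discrete, possibly empty, set with $\sum_\Sigma(1+|a|)^{-1}<\infty$.*
* **(D)** *$M$ is nonparabolic, and all its asymptotic cones are homeomorphic to $\mathbb R^3/\pm1$, with the base point at the vertex. It has a hidden symmetry of degree 4 whose components form a proper map $M\to\mathbb R^5$.*

Case (E) is known [CN, BKN]. The new content is that every manifold of infinite energy satisfies (A) or (D).

**Corollary B.** *A complete hyperkähler four-manifold has a hidden symmetry if and only if it is nonparabolic.*

**Corollary C.** *A complete hyperkähler four-manifold of infinite energy is a Gibbons–Hawking space as in (A) if and only if it is simply connected at infinity.*

**Corollary D.** *A complete nonflat Ricci-flat four-manifold with $W^+=0$ has finite fundamental group.*

Corollary D answers Question 4.6 of Li and Sun [LS] in the negative, without their finite energy hypothesis. In case (D) we obtain the hidden symmetry and the structure of the asymptotic cones. We do not obtain an explicit list of the metrics.

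**Outline.** A heat kernel identity settles the parabolic case and supplies superharmonic functions (§3). In the nonparabolic case, a cohomological obstruction prevents collapse below dimension three (§§4–5). Every three-dimensional limit then has the harmonic functions of flat $\mathbb R^3$ or $\mathbb R^3/\pm1$ (§6). Under an energy bound, the flat structure on such limits was found in [SZ]. Here the limit may have no smooth points. Finally, a dimension count solves (1) on $M$ (§7).

## 2. Conventions and standard tools

Until §8, $M$ is complete and noncompact. Put $I_0=1$, $\omega_\alpha=g(I_\alpha\cdot,\cdot)$ and $\{f,h\}_\alpha=\omega_\alpha(\nabla f,\nabla h)$. Write
$$V(x,r)=\operatorname{Vol}B(x,r),\qquad \rho(x,r)=V(x,r)/r^2 .$$
The heat kernel is $k_t$, the heat semigroup is $P_t$, and $q_t(x)=k_t(x,x)$. The minimal Green function or operator is $G$. We write $\operatorname{av}_B$ for the average over $B$, and $\asymp$ for comparability.

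For $F=(f_0,\dots,f_3)$ let $DF=\sum_a I_a\nabla f_a$. This is the Dirac operator, and
$$D^*D=-\Delta,\qquad DD^*=\nabla^*\nabla. \tag{2}$$
The first identity follows from $\operatorname{div}I_\alpha\nabla f=0$. For the second, identify vectors with one-forms. For compactly supported $\psi$,
$$\|D^*\psi\|^2=\|d^*\psi\|^2+2\|d^+\psi\|^2=\|\nabla\psi\|^2 .$$
A vector field with $D^*\psi=0$ is called a *harmonic spinor*. Harmonic spinors form an $\mathbb H$-module containing the gradients of harmonic functions.

We use the standard consequences of $\mathrm{Ric}\ge0$: Bishop–Gromov comparison, the bound $V(x,R)\ge c(R/r)V(x,r)$ for $R\ge r$, the Gaussian bounds for $k_t$ and its gradient [LY], the Poincaré and mean value inequalities, and cutoffs with bounded gradient and Laplacian. We also use the weak Harnack inequality
$$\operatorname{av}_{B_R}v\le C\Big(\inf_{B_R}v+AR^2\Big)\quad\text{if } v\ge0,\ A\geq 0\text{ and }\Delta v\le A\text{ on }B_{4R}. \tag{3}$$

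A **limit** of $M$ is a pointed measured Gromov–Hausdorff limit $(X,d,\mu,p)$ of $M_j=(M,r_j^{-2}g,\mu_j,p_j)$. The points $p_j$ and scales $r_j$ are arbitrary, and $\mu_j$ is volume normalised on the unit ball. Tangent cones of limits are limits. Let $\mathcal T$ be the space of locally Lipschitz functions on $X$ with locally bounded Laplacian. We use the following results.

* **(L1)** $X$ is an RCD$(0,4)$ space, with the calculus of [Gi], and the estimates above hold on it. Heat kernels converge locally uniformly. Sequences bounded in $W^{1,2}_{\rm loc}$ subconverge strongly in $L^2_{\rm loc}$, with lower semicontinuous energy [CC, GMS, AHT].
* **(L2)** $X$ has an essential dimension $n$. At almost every point the tangent cone is $\mathbb R^n$, and $t^{n/2}q_t$ has a finite positive limit as $t\to0$. If the sequence collapses, then $n\le3$ [CC, CoN, AHT].
* **(L3)** Each $f\in\mathcal T$ is locally a uniform and strong $W^{1,2}$ limit of functions with uniformly bounded gradient and Laplacian. Their Hessians are bounded in $L^2_{\rm loc}$ by Bochner's formula. Harmonic functions have harmonic approximations on smaller balls, and bounded sequences of harmonic functions subconverge in the same sense [GMS, AH].
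* **(L4)** If $X$ splits off $\mathbb R^m$, there are harmonic maps $u$ from balls in $M_j$ with radii tending to infinity to $\mathbb R^m$, with $|\nabla u|\le C$ and $\operatorname{av}_{B_R}(|\nabla^2u|^2+|\operatorname{Gram}(u)-1|)\to0$ for every $R$ [CC]. Here $\operatorname{Gram}(u)=(\langle\nabla u_i,\nabla u_k\rangle)$.
* **(L5)** Let $g_t=\int d_xk_t(x,y)\otimes d_xk_t(x,y)\,d\mu(y)$. Then $tV(\cdot,\sqrt t)g_t$ is uniformly bounded and tends to $c_ng$ in $L^2_{\rm loc}$ as $t\to0$. Moreover $\operatorname{div}g_t=\frac14d\Delta q_{2t}$ weakly [BGHZ].

For $f,h\in\mathcal T$, the brackets of the approximations in (L3) are bounded in $W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$. Passing to a diagonal subsequence, we obtain pointwise skew forms on $X$ with
$$|\{f,h\}_\alpha|\le|\nabla f||\nabla h|,\qquad \{f,h\}_\alpha\in W^{1,2}_{\rm loc}\quad(f,h\in\mathcal T).$$
By density, brackets converge along all strongly $W^{1,2}$-convergent sequences. Since $d\omega_\alpha=0$,
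$$\int\{f,h\}_\alpha\,d\mu=0\qquad(f,h\in W^{1,2}_{\rm loc},\ f\text{ of bounded support}). \tag{4}$$

## 3. A heat kernel identity

Let $\vec k_t$ be the heat kernel of $\nabla^*\nabla$ on $TM$, and put
$$\sigma_t(x)=q_t(x)-\tfrac14\operatorname{tr}\vec k_t(x,x),\qquad m_{t,T}=\int_t^Tq_s\,ds .$$
The next identity is a local form of the isospectrality on half-flat spaces observed by Hawking and Pope [HP].

**Lemma 3.1.** *We have $0\le\sigma_t\le q_t$, and $\sigma_t\to|\mathrm{Rm}|^2/768\pi^2$ pointwise as $t\to0$. Moreover*
$$-\Delta m_{t,T}=2\sigma_t-2\sigma_T. \tag{5}$$

*Proof.* The bounds follow from positivity of $\vec k_t(x,x)$ and Kato's inequality $\|\vec k_t\|\le k_t$. In the short-time expansions of $q_t$ and $\frac14\operatorname{tr}\vec k_t$, the first difference is the bundle curvature term $(4\pi t)^{-2}t^2|\mathrm{Rm}|^2/48$. This gives the limit.

The operator $\nabla^*\nabla$ is the Hodge Laplacian, and it commutes with each $I_a$. So (2) gives
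$$-\partial_te^{-t\nabla^*\nabla}=\sum_aI_a\,dP_td^*I_a^{-1}.$$
Put $e_t=\operatorname{tr}d_xd_yk_t|_{x=y}$. Taking traces on the diagonal gives $\partial_t\sigma_t=\partial_tq_t+e_t$. The right side equals $\frac12\Delta q_t$. Integrate in $t$. ∎

**Proposition 3.2.** *If $M$ is parabolic, then $\int|\mathrm{Rm}|^2\le C$ for a universal $C$.*

*Proof.* Fix $p$ and let $T\ge2t$. By (5) and the maximum principle on an exhaustion,
$$2\int_0^TP_s\sigma_t(p)\,ds\le m_{t,T}(p)+2\int_0^TP_sq_T(p)\,ds .$$
The Gaussian bounds give $P_sq_T(p)\le Cq_T(p)$ for $s\le T$. Also $Tq_T\le2m_{t,T}$, since $q_s$ decreases. So the right side is at most $Cm_{t,T}(p)$.

For $y\in B(p,R)$ and $s\ge R^2$ we have $k_s(p,y)\ge cq_s(p)$. Therefore
$$m_{R^2,T}(p)\int_{B(p,R)}\sigma_t\le Cm_{t,T}(p).$$
Parabolicity means that $m_{t,T}(p)\to\infty$ as $T\to\infty$. Hence $\int_{B(p,R)}\sigma_t\le C$. Let $t\to0$ using Fatou's lemma, and then let $R\to\infty$. ∎

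**In §§4–7, $M$ is nonparabolic, and constants may depend on $M$.**

## 4. A cohomological obstruction

**Proposition 4.1.** *If $\gamma$ is a closed compactly supported two-form with $\int\gamma\wedge\gamma=0$, then $\int\gamma\wedge\omega_\alpha=0$ for all $\alpha$.*

*Proof.* Write $\gamma^+=-\frac12\sum\gamma_\alpha\omega_\alpha$, and set $v_\alpha=G\gamma_\alpha$ and $a=\sum\iota_{\nabla v_\alpha}\omega_\alpha$. Then $d^+a=\gamma^+$. The $v_\alpha$ have finite energy, so $a,da\in L^2$ by Bochner's formula. Stokes' theorem gives $\int(\gamma-da)\wedge(\gamma-da)=0$. Since $\gamma-da$ is anti-self-dual, $\gamma=da$.

Suppose the conclusion fails. After rotating the triple and scaling $\gamma$, we may assume $\int\gamma_1=1$ and $\int\gamma_2=\int\gamma_3=0$. Fix $p$ and write
$$G=G(p,\cdot),\quad b=|\nabla G|,\quad n=\nabla G/b,\quad H=\nabla^2G,\quad V(r)=V(p,r).$$
Put $w=(v_1-G,v_2,v_3)$ and $E=|\nabla^2w|$. Outside a compact set $da=0$. Evaluating this on $(n,I_1n)$ gives $|H(n,n)+H(I_1n,I_1n)|\le CE$. Hence
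$$\sqrt2\,|H(n,n)|\le|H|+CE. \tag{6}$$

*Decay estimates.* The components of $w$ are potentials of compactly supported measures of total mass zero. The semigroup law gives
$$|\nabla_x\nabla_yk_t|\le Ct^{-1}V(x,\sqrt t)^{-1}e^{-d^2/Ct}.$$
Using $V(s)\ge c(s/r)V(r)$, we get $|\nabla w|\le C/V(r)$ at large distance $r$. By Bochner's formula on dyadic annuli,
$$\int_{M\setminus B_r}E^2\le\frac C{r^2V(r)}. \tag{7}$$
Similarly, at distance $r$,
$$b\le C\int_r^\infty\frac{ds}{V(s)}\le\frac{Cr\log r}{V(r)}. \tag{8}$$
For the last inequality, split the integral at $r^4$, and use $\int^\infty s\,ds/V(s)<\infty$ and $V(r)\le Cr^4$. Both $G$ and $b$ tend to zero at infinity.

*A differential inequality.* For small $t>0$ put $A(t)=\int_{G=t}b^3$. Testing $\Delta b^2=2|H|^2$ against functions of $G$ shows that $A\in W^{2,1}_{\rm loc}$, with
$$A'=2\int_{G=t}bH(n,n),\qquad A''=2\int_{G=t}|H|^2/b$$
almost everywhere. Since $\int_{G=t}b=1$, we have $A>0$ and $A(0+)=0$. By convexity, $A$ is increasing and $y:=A'/A\ge1/t$.

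Let $\epsilon(t)^2=A^{-1}\int_{G=t}E^2/b$. Cauchy–Schwarz and (6) give $y\le(y'+y^2)^{1/2}+C\epsilon$, and so $y'\ge-2C\epsilon y$. If $\int_0\epsilon\,dt<\infty$, then $y$ stays bounded as $t\to0$, which is a contradiction. It remains to prove this integrability.

*Integrability.* Let $\tau(r)=\min_{\bar B_r}G$. Then
$$\frac{cr^2}{V(r)}\le\tau(r)-\tau(2r)\le\frac{Cr^2\log r}{V(r)}. \tag{9}$$
The lower bound holds because $G-\tau(2r)$ dominates the Dirichlet Green function of $B_{2r}$. The upper bound follows from (8).

Follow a minimal geodesic from $p$ to a minimum point of $G$ on $\partial B_{4r}$. By (9), it contains a point $x\notin B_{2r}$ with $G(x)\le\tau(2r)$ and $b(x)\ge cr/V(r)$. By (8) and (9), we have $\tau(8r)\le G\le\tau(r)$ on $B'=B(x,c'r/\log r)$. The function $b^4$ is subharmonic, so
$$\frac{cV(r)}{\log^4r}\Big(\frac r{V(r)}\Big)^4\le\int_{B'}b^4\le A(\tau(r))\big(\tau(r)-\tau(8r)\big).$$
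Thus $A(\tau(r))\ge cr^2V(r)^{-2}\log^{-5}r$. Together with (7) and (9), this gives
$$\int_{\tau(2r)}^{\tau(r)}\epsilon\,dt\le\Big(\int_{M\setminus B_r}E^2\Big)^{1/2}\Big(\frac{\tau(r)-\tau(2r)}{A(\tau(2r))}\Big)^{1/2}\le\frac{C\log^3r}r .$$
This is summable over dyadic $r$. ∎

## 5. Limits have dimension at least three

The following lemma will be used twice.

**Lemma 5.1.** *Let $(Y,\nu)$ be a standard $\sigma$-finite measure space. Let $\partial_1,\dots,\partial_m$ be skew-symmetric operators on a dense subspace $\mathcal F\subset L^2$ that is complete in their joint graph norm. Suppose that $\langle\partial_if,\partial_kh\rangle$ is symmetric in $i,k$. Suppose also that $\Phi(f)\in\mathcal F$ and $\partial_i\Phi(f)=\Phi'(f)\partial_if$ whenever $f\in\mathcal F$ and $\Phi$ is a Lipschitz $C^1$ function with $\Phi(0)=0$. Let $L$ be the operator of the form $\sum\|\partial_if\|^2$, and let $\mathcal R=(1+L)^{-1}$.*

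1. *If $f\in\mathcal F$ and all $\partial_i\mathcal Rf$ lie in $\mathcal F$, then $\partial_i\mathcal Rf=\mathcal R\partial_if$.*
2. *If this identity holds for all $f\in\mathcal F$, then the $\partial_i$ generate a measure-preserving action $T_v$ of $\mathbb R^m$. The common domain of its generators is $\mathcal F$, and*
$$e^{-tL}=\int(4\pi t)^{-m/2}e^{-|v|^2/4t}\,T_v\,dv .$$

*Proof.* (1) Put $u=\mathcal Rf$. The hypotheses give $\partial_i\partial_ku=\partial_k\partial_iu$ and $Lu=-\sum\partial_k^2u$. For $h\in\mathcal F$,
$$\sum_k\langle\partial_k\partial_iu,\partial_kh\rangle=\sum_k\langle\partial_k^2u,\partial_ih\rangle=\langle u-f,\partial_ih\rangle=\langle\partial_if-\partial_iu,h\rangle .$$
This is the claim.

(2) The bounded operators $\partial_i\mathcal R^{1/2}$ commute with $\mathcal R$. So on each bounded spectral subspace of $L$, the $\partial_i$ are bounded commuting skew operators with $L=-\sum\partial_i^2$. This gives a unitary group $T_v$ with the stated domain and formula.

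By the chain rule, $t\mapsto\Phi(T_{tv}f)$ solves the same evolution equation as $T_{tv}\Phi(f)$, so the two are equal. Taking $\Phi$ with fixed points exactly $0$ and $1$ shows that $T_v$ preserves indicator functions. It therefore acts on the measure algebra. Mackey's theorem [Ma] realises it as a point action. ∎

Call vector fields $\psi_j$ on $M_j$ *almost parallel* if they are uniformly bounded on balls with radii tending to infinity, and
$$\operatorname{av}_{B_R}\big(|\nabla\psi_j|^2+\big||\psi_j|^2-1\big|\big)\to0\quad\text{for every }R.$$

**Proposition 5.2.** *If almost parallel fields exist, the limit $X$ splits off $\mathbb R^3$. Every limit has essential dimension at least three.*

*Proof.* As with the brackets, the functions $\langle I_a\psi_j,\nabla f_j\rangle$ converge. They define derivations $b_0,\dots,b_3$ on $X$ with $\sum(b_af)^2=|\nabla f|^2$. The divergences and commutators of the fields $I_a\psi_j$ tend to zero in $L^2_{\rm loc}$. Hence the $b_a$ satisfy the hypotheses of Lemma 5.1 with $\mathcal F=W^{1,2}(X)$. Bochner's formula on $M_j$ gives $\|\nabla b_a\mathcal Rf\|\le C\|f\|$, first for bounded $f\in L^2$ and then for all $f\in L^2$.

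We obtain a measure-preserving $\mathbb R^4$-action that preserves $|\nabla f|$. By the Sobolev-to-Lipschitz property of RCD spaces, it is a continuous isometric action. The formula for $e^{-tL}$ and the positivity of $k_t$ show that every orbit has full measure. So the action is transitive. Since $|\nabla f|^2=\sum(b_af)^2$, the metric is the flat quotient metric. Thus $X=\mathbb R^a\times T^b$ with $a\ge1$, the measure is Haar measure, and the brackets have constant coefficients.

Suppose $a\le2\le a+b$. Then $X$ has a Riemannian submersion with compact fibres onto a flat surface. Let $u_1,u_2$ be Euclidean coordinates on a small disc in that surface, and let $\chi\geq0$ be a bump function on the disc. Approximate $u$ by $u^j$ as in (L3). On the corresponding region of $M_j$, the form
$$\gamma_j=\chi(u^j)\,du_1^j\wedge du_2^j$$
is closed and compactly supported, and $\gamma_j\wedge\gamma_j=0$. The normalised integrals of $\gamma_j\wedge\omega_\alpha$ converge to $\int\chi(u)\{u_1,u_2\}_\alpha\,d\mu$. Here $(\{u_1,u_2\}_\alpha)_\alpha$ is a constant unit vector. This contradicts Proposition 4.1. So $X$ is $\mathbb R$ or splits off $\mathbb R^3$.

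To exclude $\mathbb R$, we rescale as in Kapovitch–Wilking [KW]. By the maximal inequality, we may move the base points a bounded distance so that the averages in the definition of almost parallel tend to zero uniformly over radii at most 1. Fix a small $\delta>0$. Let $s_j\le1$ be the largest scale at which $s_j^{-1}M_j$ has pointed Gromov–Hausdorff distance $\delta$ from $\mathbb R$. This scale exists because $M_j$ is smooth, and $s_j\to0$. The rescaled sequence still has almost parallel fields. Its limit is not $\mathbb R$ and does not split off $\mathbb R^3$, a contradiction.

Finally, apply the first assertion to a tangent cone $\mathbb R^n$ of any limit, using (L4). ∎

**Lemma 5.3.** *There is $\beta>0$ such that $\rho(x,r)\le C(r/R)^\beta\rho(x,R)$ for all $x$ and all $r\le R$.*

*Proof.* We claim that there is $\theta>0$ such that, for all $x$ and $R$, some $s\in[\theta R,R]$ has $\rho(x,s)\le\rho(x,R)/2$. Iterating this and using Bishop–Gromov proves the lemma.

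If the claim fails, some limit has $\rho(p,s)\ge1/2$ for all $s\le1$. Then $m_{t,1}(p)\le C\log(1/t)$. By (3) and (5), $\operatorname{av}_{B_1}m_{t,1}\le C(1+\log(1/t))$. But Proposition 5.2 and (L2) give $\liminf_{t\to0}\sqrt t\,m_{t,1}>0$ almost everywhere. This contradicts Fatou's lemma. ∎

Consequently $m_t:=m_{t,\infty}$ passes to limits. On $M$ and on every limit,
$$m_t(x)\asymp\frac1{\rho(x,\sqrt t)},\qquad G(x,y)\asymp\frac1{\rho(x,d(x,y))},\qquad-\Delta m_t=2\sigma_t\ge0. \tag{10}$$
On a limit, $\sigma_t$ denotes the weak limit of the normalised functions on $M_j$.

The linear dependence on $s$ in the next lemma is essential.

**Lemma 5.4.** *There is $\delta>0$ with the following property. If $s=\sigma_{r^2}(x)/q_{r^2}(x)<\delta$ at $x\in M$, then there are a harmonic map $u:B(x,16r)\to\mathbb R^3$ with $|\nabla u|\le C$, and a matrix-valued $e\in W_0^{1,2}(B(x,8r))$, such that*
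$$\operatorname{av}_{B(x,8r)}\big(|e|^2+r^2|\nabla e|^2\big)\le Cs,\qquad \operatorname{Gram}(u)\ge\tfrac12\ \text{ on }B(x,4r)\cap\{|e|\le\tfrac1{10}\}.$$

*Proof.* Take $r=1$ and a unit vector $v\in T_xM$. Put $k_t=k_t(\cdot,x)$ and $\psi_t=\vec k_t(\cdot,x)v/k_t$. Then $|\psi_t|\le1$, and $w_t=k_t(1-|\psi_t|^2)$ satisfies
$$(\partial_t-\Delta)w_t=2k_t|\nabla\psi_t|^2 .$$
The matrix $\vec k_1(x,x)$ is symmetric and commutes with the $I_\alpha$, so it is scalar. Therefore $w_1(x)\le2\sigma_1(x)$. Duhamel's inequality gives, for $0<t<1$,
$$P_{1-t}w_t(x)+2\int_t^1P_{1-\tau}(k_\tau|\nabla\psi_\tau|^2)(x)\,d\tau\le2\sigma_1(x).$$
By the Gaussian lower bound, some $\psi=\psi_t$ with $t\in[\frac13,\frac23]$ satisfies
$$\operatorname{av}_{B_R}(1-|\psi|^2+|\nabla\psi|^2)\le C_Rs\quad\text{for all }R\geq1 .$$
By compactness, Proposition 5.2 and (L4), there is a harmonic $u$ on $B_{16}$ with $|\nabla u|\le C$, whose error in (L4) is as small as we wish if $\delta$ is small.

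Put $c_{ia}=\langle\nabla u_i,I_a\psi\rangle$. On $B_8$ write $c=h+e$, with $h$ harmonic and $e\in W_0^{1,2}$. Since $\operatorname{div}\nabla^2u_i=0$, for $\varphi\in W^{1,2}_0(B_8)$ we have
$$\int\langle\nabla c_{ia},\nabla\varphi\rangle=\int\langle\nabla u_i,I_a\nabla_{\nabla\varphi}\psi\rangle-\int\varphi\langle\nabla^2u_i,\nabla I_a\psi\rangle .$$
Bochner's formula gives $\int\varphi^2|\nabla^2u|^2\le C\int|\nabla\varphi|^2$. So the right side is at most $C\|\nabla\psi\|\|\nabla\varphi\|$. Taking $\varphi=e_{ia}$ and using the Poincaré inequality gives the estimate for $e$.

The energy of $h$ is at most that of $c$, which is small. So $h$ is almost constant on $B_4$. Also $cc^T=|\psi|^2\operatorname{Gram}(u)$ is close to $1$ in mean. Thus $hh^T$ is uniformly close to $1$ on $B_4$. Where $|e|\le\frac1{10}$, we get $\operatorname{Gram}(u)\ge cc^T\ge\frac12$. ∎

## 6. Three-dimensional limits

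Let $\mathcal B$ be the algebra of bounded $W^{1,2}$ functions on $X$ with bounded support.

**Theorem 6.1.** *Let $X$ be a limit of essential dimension three. There is a homeomorphism $X\cong\mathbb R^3/\Gamma$, with $\Gamma=\{1\}$ or $\{\pm1\}$, that has the following properties.*

1. *The measure $\mu$ is equivalent to Lebesgue measure $dx$, and $\mathcal B$ consists of the bounded, compactly supported, $\Gamma$-invariant functions in $H^1(\mathbb R^3)$. With $\partial$ the Euclidean gradient,*
$$\langle\nabla f,\nabla h\rangle\,\mu=\partial f\cdot\partial h\,dx,\qquad\{f,h\}_\alpha\,\mu=(\partial f\times\partial h)_\alpha\,dx .$$
*In particular, the harmonic functions on open subsets of $X$ are the Euclidean ones.*
2. *The ball $B(x,r)$ lies between the Euclidean balls about $x$ of radii $C^{-1}\rho(x,r)$ and $C\rho(x,r)$, with $C$ independent of $X$.*

### Step 1. The conformal factor

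Put $W_t=\sqrt t\,m_t$. These functions are superharmonic, and $t^{3/2}q_t\le CW_t$. By (L2) they converge almost everywhere to
$$W=2\lim_{t\to0}t^{3/2}q_t\in(0,\infty).$$
In the Gibbons–Hawking examples, $W$ is a multiple of the square root of the limiting potential.

On each bounded set $\Omega$, for small $t$,
$$W_t\ge c_\Omega,\qquad\int_\Omega W_t\le C_\Omega,\qquad\int_\Omega|\nabla\min(W_t,N)|^2\le C_\Omega N. \tag{11}$$
The first two bounds follow from (3) and the almost everywhere convergence. For the third, test $-\Delta W_t\geq0$ against $\eta\min(W_t,N)$, where $\eta$ is a cutoff. This bounds the integral by $2N\int W_t|\Delta\eta|$.

The same bounds hold for $W$. By (3), we also have $\operatorname{av}_{B(p,R)}W\le C$ for $R\ge1$.

### Step 2. Frames exist outside a set of zero capacity

For $u\in\mathcal T^3$ let
$$S(u,N)=\{x\in B(p,N):\ \det\operatorname{Gram}(u)\ge1/N,\ W\le N\}.$$

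**Claim.** *For each bounded $\Omega$ there are $\chi_n\in\mathcal B$ with $0\le\chi_n\le1$, each vanishing outside finitely many sets $S(u,N)$, such that*
$$\chi_n\to1\text{ a.e. on }\Omega,\qquad\int_\Omega W|\nabla\chi_n|^2\,d\mu\to0. \tag{12}$$

Cover a neighbourhood of $\bar\Omega$ by finitely many balls $B$ of small radius $r$ whose doubles have bounded overlap. Put $s_B=\int_B\sigma_{r^2}\,d\mu$. By (10) and (11),
$$\sum_Bs_B\le C/r,\qquad\mu(B)\le Cr^3 .$$
Since $q_{r^2}\asymp1/\mu(B)$ on $B$, the approximating balls contain points where $\sigma_{r^2}/q_{r^2}\le Cs_B+o(1)$.

Let $\eta_B$ be a standard cutoff, equal to 1 on $B$ and supported in $2B$. If $Cs_B\ge\delta$, set $\zeta_B=\eta_B$. Otherwise take limits of $u$ and $e$ from Lemma 5.4, cut $u$ off outside $3B$, and set $\zeta_B=\eta_B\min(1,10|e|)$. In both cases
$$\int(\zeta_B^2+r^2|\nabla\zeta_B|^2)\le Cs_B\,\mu(B).$$

So $\zeta_r=\max_B\zeta_B$ is bounded in $W^{1,2}$ and tends to zero in $L^2$ as $r\to0$. In our neighbourhood, the set $\{\zeta_r<1\}$ is covered almost everywhere by finitely many sets $\{\operatorname{Gram}(u)\ge\frac12\}$. By Mazur's lemma, finite convex combinations $\zeta$ of the $\zeta_r$ tend to zero strongly in $W^{1,2}$. They have the same covering property.

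Let $\theta_N(W)$ equal 1 for $W\le N$, vanish for $W\ge N^2$, and be linear in $\log W$ in between. Summing (11) dyadically gives $\int_\Omega W|\nabla\theta_N(W)|^2\le C/\log N$. Now take $(1-\zeta)\theta_N(W)$ times a fixed cutoff, choosing first $N$ and then $\zeta$. This proves the claim.

### Step 3. Calculus on a double cover

The inner products and brackets of three gradients on $M_j$ are those of three vectors in $\mathbb H$. This is a closed condition, so it holds almost everywhere on $X$. Thus almost every tangent space, with its brackets, is a hyperplane $\xi^\perp\subset\mathbb H$ with $|\xi|=1$. The orthonormal frame $e_\alpha=I_\alpha\xi$ satisfies
$$\{f,h\}_1=e_2f\,e_3h-e_3f\,e_2h\quad\text{and cyclically.}$$
This determines the frame up to a common sign. Let $\tilde X\to X$ be the measurable double cover of these frames. Functions on $X$ are the even functions on $\tilde X$. On $\tilde X$ put
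$$\partial_\alpha=We_\alpha,\qquad\nu=W^{-2}\mu,\qquad J_u=\det(e_\alpha u_i).$$
The sign of $J_u$ distinguishes two sheets over $S(u,N)$.

Call a function on $\tilde X$ *regular* if, on each such sheet, it agrees almost everywhere with an element of $\mathcal B$. Gradients are local on measurable sets. So the derivatives of a regular function are well defined and obey the product and chain rules.

The functions $W^{\pm1}$ are regular by (11). The matrix $(e_\alpha u_i)$ is a smooth function of the brackets $\{u_i,u_k\}_\alpha$ on each sheet, because these brackets form its cofactor matrix. Expanding $\nabla f$ in the $\nabla u_i$ then shows that $e_\alpha f$ is regular for every $f\in\mathcal T$.

Let $\mathcal A$ consist of the regular functions that vanish outside the sheets over finitely many $S(u,N)$. A *basic* function is an element of $\mathcal B$ that vanishes outside $S(u,N)$, placed on one sheet and extended by zero. Basic functions are regular. Indeed, on an overlap,
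$$J_uJ_{u'}=\det\langle\nabla u_i,\nabla u'_k\rangle$$
is a Sobolev function bounded away from zero in absolute value, so its sign agrees there with an element of $\mathcal B$.

Lipschitz functions of $d(p,\cdot)$, $\det\operatorname{Gram}(u)$ and $W$ give cutoffs equal to 1 on $S(u,N)$ and zero outside $S(u,2N)$. By a partition of unity, $\mathcal A$ is spanned by basic functions. By Step 2, it is dense in $L^2(\tilde X,\nu)$.

### Step 4. Integration by parts

We claim that, for $\varphi\in\mathcal A$ and regular $h$,
$$\int(\partial_\alpha\varphi\,\partial_\beta h-\partial_\beta\varphi\,\partial_\alpha h)\,d\nu=0,\qquad\int\partial_\alpha\varphi\,d\nu=0. \tag{13}$$
We may take $\varphi$ basic, on the sheet $J_u>0$ over $S(u,N)$. The first identity is then (4).

For the second, we first adapt an argument of [BGHZ] to prove
$$\int\big(\langle\nabla\varphi,\nabla f\rangle+\varphi\operatorname{tr}\operatorname{Hess}f\big)W\,d\mu=0\qquad(f\in\mathcal T). \tag{14}$$
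Put $\pi_t=\frac14\Delta q_{2t}=\frac12\operatorname{tr}g_t+\frac14\partial_t(q_{2t})$. By (L5), every $\varphi_t\in\mathcal B$ satisfies
$$\int g_t(\nabla\varphi_t,\nabla f)+\varphi_t\langle g_t,\operatorname{Hess}f\rangle=\int\pi_t\big(\langle\nabla\varphi_t,\nabla f\rangle+\varphi_t\Delta f\big).$$
We have $t^{5/2}(|g_t|+|\pi_t|)\le CW_t$, and $t^{5/2}g_t\to cWg$ locally in measure with $c>0$. Since $q_t$ is convex in $t$, the asymptotic formula $q_t\sim\frac12Wt^{-3/2}$ can be differentiated. So $t^{5/2}\pi_t$ tends in measure to a universal multiple of $W$. The multiple is zero, because $\pi_t=0$ on $\mathbb R^3$.

Take $\varphi_t=\varphi\,\theta(W_t)$, where $\theta$ is Lipschitz, equals 1 on $[0,N+1]$ and vanishes beyond $N+2$. By (11), $\varphi_t\to\varphi$ weakly in $W^{1,2}$, as well as boundedly almost everywhere. Only the set $\{W_t\le N+2\}$ contributes to the integrals, and there the rescaled coefficients are uniformly bounded. So we can multiply by $t^{5/2}$ and pass to the limit. This gives (14).

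Let $X_i$ be the vector fields dual to $du_i$, and put $du=J_uW\mu$. Apply (14) with $f=u_k$ and test function $\varphi J_u(\operatorname{Gram}(u)^{-1})_{ik}$, and sum over $k$. The Hessian terms cancel by the Piola identity. This is the algebraic identity in the first and second derivatives of $u$ which, in $\mathbb R^3$, reads $\operatorname{div}(J_uX_i)=0$. What remains is
$$\int X_i\varphi\,du=0. \tag{15}$$

Let $b^\alpha=(W^{-1}\langle e_\alpha,X_i\rangle)_i$ and $X\varphi=(X_i\varphi)_i$. By linear algebra,
$$\{\varphi,h\}_\alpha\,\mu=\det(b^\alpha,X\varphi,Xh)\,du,\qquad(\partial_1\varphi)\,\nu=X\varphi\cdot(b^2\times b^3)\,du .$$
Use (4) with $h=u_l$, and integrate by parts with (15). Since $\varphi$ and $N$ are arbitrary, this gives $X_ib_k^\alpha=X_kb_i^\alpha$. Hence $\sum_iX_i(b^2\times b^3)_i=0$. A second use of (15) gives $\int\partial_1\varphi\,d\nu=0$. The other indices are the same, so (13) holds.

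Let $\mathcal F$ be the closure of $\mathcal A$ in the norm $\big(\int(f^2+|\partial f|^2)\,d\nu\big)^{1/2}$. By (13), the $\partial_\alpha$ are closable and satisfy the standing hypotheses of Lemma 5.1.

We have $|\partial f|^2\nu=|\nabla f|^2\mu$, and $\nu\le C\mu$ locally. So (12) shows that the even part of $\mathcal F$ is the closure of $\mathcal B$. On even functions, our form is therefore the time change of the Dirichlet form of $X$ by $\nu$. Its Green operator is
$$G_\nu s=\int G(\cdot,y)s(y)\,d\nu(y)$$
by [FOT, §6.2].

### Step 5. Second derivatives

**Claim.** *Let $s$ be a bounded function on $X$ with bounded support, and let $f=G_\nu s$. Then the components of $Z=\partial f$ lie in $\mathcal F$, and $\|\partial Z\|_{L^2(\nu)}\le C\|s\|_{L^2(\nu)}$ with $C$ universal.*

Since $-\Delta f=W^{-2}s$ is bounded, $f\in\mathcal T$. So $Z$ is regular. Also $Z\in L^2(\nu)$, because $f$ has finite energy. By (13), the matrix $H=\partial Z$ is symmetric with trace $-s$.

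Let $\mathcal Q(A)=\operatorname{tr}A^2-(\operatorname{tr}A)^2$. This quadratic form vanishes on matrices of rank one. By (13), $\int\mathcal Q(\partial Y)\,d\nu=0$ for $Y\in\mathcal A^3$.

Put $w=\min(1,(N/|Z|)^{1/2})$. The exponent $\frac12$ is that of Stein and Weiss [SW]. Where $|Z|>N$, with $n=Z/|Z|$,
$$\mathcal Q(\partial(wZ))=w^2\big(|H|^2-s^2-|Hn|^2-sH(n,n)\big).$$
A trace-free symmetric $3\times3$ matrix $H^\circ$ satisfies $|H^\circ n|^2\le\frac23|H^\circ|^2$. So almost everywhere
$$\mathcal Q(\partial(wZ))\ge c|\partial(wZ)|^2-Cs^2 .$$
Take $Y=\zeta wZ$ with $\zeta\in\mathcal A$ and $0\le\zeta\le1$. Since $|wZ|^2\le NW|\nabla f|$, Cauchy–Schwarz gives
$$\int|\partial Y|^2d\nu\le C\int s^2d\nu+CN\int|\nabla\zeta|^2\,W|\nabla f|\,d\mu .$$

Choose $\zeta=\eta_R\chi_n$, where $\eta_R$ is a standard cutoff for $B_R\subset B_{2R}$ and $\chi_n$ comes from (12) with $\Omega=B_{2R}$. The contribution of $\nabla\chi_n$ tends to zero. For large $R$, (10) and the gradient estimate give $|\nabla f|\le C_fR/V(p,R)$ on $B_{2R}\setminus B_R$. The averages of $W$ are bounded, so the contribution of $\nabla\eta_R$ is $O(N/R)$. Let $n$, then $R$, then $N$ tend to infinity. Weak compactness in $\mathcal F$ proves the claim.

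### Step 6. Translations

Let $\varphi\ge0$ be even and bounded, with bounded support, and let $f=\mathcal R\varphi$. Then $f$ is bounded and nonnegative, and $G_\nu\varphi=f+G_\nu f$. Hence $\langle G_\nu f,f\rangle\le\langle G_\nu\varphi,\varphi\rangle<\infty$.

By dominated convergence, $G_\nu(\varphi-1_{B_n}f)\to f$ in energy. Step 5 then gives $\partial_\alpha f\in\mathcal F$ and $\|\partial\partial f\|\le C\|\varphi\|$. By linearity and density, this holds for all even $\varphi\in L^2(\nu)$.

Lemma 5.1(1) now gives $\partial_\alpha\mathcal R=\mathcal R\partial_\alpha$ on even elements of $\mathcal F$. Since $\partial_\alpha$ reverses parity and $\mathcal R$ preserves it, taking adjoints gives the same identity on odd elements. So Lemma 5.1(2) applies. The exchange of sheets conjugates $T_v$ to $T_{-v}$. We obtain a measure-preserving action of $\mathbb R^3\rtimes\{\pm1\}$ on $\tilde X$.

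### Step 7. Identification of $X$

For $y\in\tilde X$ lying over $x$, let $\Phi(v)\in X$ be the projection of $v\cdot y$. Integrating the formula for $e^{-tL}$ in time gives, for almost every $y$,
$$\Phi_*\frac{dv}{4\pi|v|}=G(x,\cdot)\,\nu .$$
Since $G>0$, the orbit of such a $y$ under $\mathbb R^3\rtimes\{\pm1\}$ has full measure. Its stabiliser $\Gamma$ contains no nonzero translation. Otherwise $\Phi$ would be periodic, and the left side would give infinite mass to balls. So $\Gamma$ is trivial or is generated by one point reflection, whose centre we take as the origin.

Thus $\Phi:\mathbb R^3/\Gamma\to X$ is an isomorphism of measure spaces, with $\nu$ a constant multiple of Lebesgue measure. The $\partial_\alpha$ are the coordinate derivatives, and the even part of $\mathcal F$ is $H^1(\mathbb R^3)^\Gamma$. After a dilation of $\mathbb R^3$, the identities in (1) hold and the two Green functions agree almost everywhere. By (10),
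$$\rho\big(\Phi a,d(\Phi a,\Phi a')\big)\asymp\operatorname{dist}_{\mathbb R^3/\Gamma}(a,a') \tag{16}$$
for almost every pair $(a,a')$.

The function $\rho(x,d(x,x'))$ is continuous on $X\times X$. It vanishes exactly on the diagonal and tends to infinity as $x'\to\infty$. Consider the set of $a$ for which (16) holds for almost every $a'$. It has full measure. Approaching one point of this set through points that are good for both it and a second point shows that (16) holds for every pair in the set.

So $\Phi$ and its inverse preserve Cauchy sequences on dense subsets. Hence $\Phi$ extends to a homeomorphism satisfying (16). Assertion (2) follows from (16) and Lemma 5.3. The description of $\mathcal B$ follows by truncating and cutting off approximations in $\mathcal F$. This proves Theorem 6.1. ∎

## 7. Construction of the hidden symmetry

Assume now that $M$ does not have Euclidean volume growth. By (L2) and Proposition 5.2, Theorem 6.1 applies to every asymptotic cone. Put
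$$d=0\ \text{ if some cone has }\Gamma=\{1\},\qquad d=1\ \text{ otherwise.}$$
Fix $p\in M$. In any cone, let $a\in\mathbb R^3$ lie over the base point.

### Blowing down spinors

Let $\psi_j$ be harmonic spinors on balls of a fixed radius in a blow-down sequence $M_j$, bounded in $L^2(\mu_j)$. For a cutoff $\chi$, put $F_j=GD^*(\chi\psi_j)$. By (2), $\chi\psi_j-DF_j$ is parallel and square integrable, so it vanishes. Also $\|\nabla F_j\|=\|\chi\psi_j\|$, and $F_j$ is harmonic where $\chi=1$. There the $F_j$ subconverge modulo constants, by (L3), to a harmonic $F=(f_0,\dots,f_3)$.

Let $\mathbf i_0,\dots,\mathbf i_3$ be the standard basis of $\mathbb H$, and put $\hat\psi=\sum_{b,\alpha}\partial_\alpha f_b\,\mathbf i_b\mathbf i_\alpha$. The function $|DF_j|^2$ is a sum of inner products and brackets. So Theorem 6.1 gives
$$|\psi_j|^2\mu_j\to|\hat\psi|^2dx\quad\text{locally}.$$
Applied to differences, this shows that $\hat\psi$ is independent of the choice of potentials. The construction is $\mathbb H$-linear. The limit is harmonic and satisfies
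$$\sum_\alpha(\partial_\alpha\hat\psi)\,\mathbf i_\alpha=0. \tag{17}$$
It is odd if $\Gamma=\{\pm1\}$.

### A three-circle lemma

We pass from the cones to $M$ by a three-circle argument, as in [DS], but with $\rho$ in place of the radius. For large $\Lambda$, choose $r_i$ with $\rho(p,r_i)=\Lambda^i$. By Lemma 5.3 and Bishop–Gromov, $4\le r_{i+1}/r_i\le C(\Lambda)$. So every cone arises, up to scale, from a subsequence of the $r_i$. Define
$$N_i(\psi)=\Lambda^{-(2d+4)i}\int_{B(p,r_i)}|\psi|^2 .$$

**Lemma 7.1.** *If $\Lambda$ is large, there is $i_0$ such that $2N_i\le N_{i-1}+N_{i+1}$ for all $i\ge i_0$ and all harmonic spinors on $B(p,r_{i+1})$.*

*Proof.* For a Euclidean harmonic map $\hat\psi$ we have
$$\int_{|x-a|<s}|\hat\psi|^2=\sum_{l\ge0}c_ls^{2l+3},\qquad c_l\ge0 .$$
Split the sum into the terms with $l\le d$ and those with $l\ge d+1$. By Theorem 6.1(2), on any cone, the three corresponding quantities satisfy
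$$N_0\le C\Lambda^{-1}(N_{-1}+N_1),$$
with $C$ independent of $\Lambda$ and of the cone. Take $\Lambda>2C$. If the lemma failed for arbitrarily large $i$, we could normalise the middle term and blow down. The limit would have $N_0=1$ and $N_{-1}+N_1\le2$, a contradiction. ∎

Let $\mathcal S$ be the $\mathbb H$-module of global harmonic spinors for which $N_i$ is bounded. Let $E$ be the space of real harmonic functions $f$ with $f(p)=0$ and $\nabla f\in\mathcal S$.

**Lemma 7.2.** *If $\Lambda$ is large, then $\dim_{\mathbb C}\mathcal S\le2d+2$ and $\dim_{\mathbb R}E\ge2d+3$.*

*Proof.* Fix a cone along a subsequence $r_{i_j}$, with $\Gamma$ trivial if $d=0$.

A bounded convex sequence is nonincreasing. So any normalised blow-down of $\psi\in\mathcal S$ is entire and satisfies $\int_{|x-a|<s}|\hat\psi|^2=O(s^{2d+4})$. It is therefore a polynomial of degree at most $d$. For $d=0$, the constants have real dimension 4. For $d=1$, the blow-down is odd, hence linear, and (17) leaves real dimension $12-4=8$. Families that are orthonormal on $B(p,r_{i_j})$ have orthonormal limits. This proves the first bound.

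The homogeneous harmonic polynomials of degree $d+1$ form a space of dimension $2d+3$, and they descend to the cone. Their gradients have degree $d$, so they satisfy $N_1\le C\Lambda^{-1}N_0\le\frac12N_0$. By (L3), there are $(2d+3)$-dimensional spaces of harmonic functions on $B(p,r_{i_j+1})$, vanishing at $p$, whose gradients satisfy $N_{i_j+1}\le N_{i_j}$.

By Lemma 7.1, $N_i$ is nonincreasing on these spaces for $i_0\le i\le i_j$. Choose bases that are orthonormal for $N_{i_0}$, and let $j\to\infty$. Elliptic estimates give $2d+3$ independent elements of $E$. ∎

### The dimension count

Put $\ell=2d+2$. For $\phi_i\in E\otimes\mathbb C$, the equations (1) define the kernel of a complex linear map
$$(E\otimes\mathbb C)^{\ell+1}\longrightarrow\mathcal S^{\ell+2}.$$
By Lemma 7.2, the source has dimension at least $(\ell+1)^2$, and the target has dimension at most $\ell(\ell+2)=(\ell+1)^2-1$. **So $M$ has a hidden symmetry $Q$ of degree $\ell$.**

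Since $D_1\phi=I_2D_0\bar\phi$, the antilinear involution $\phi_i\mapsto(-1)^i\bar\phi_{\ell-i}$ preserves the kernel. We choose $Q$ fixed by it, and regard $Q$ as a map $M\to\mathbb R^{\ell+1}$. For $x\in\mathbb R^3$ put
$$x(\lambda)=(x_2+ix_3)+2ix_1\lambda+(x_2-ix_3)\lambda^2 .$$

**Lemma 7.3.** *The map $Q$ is proper. If $d=0$, every cone has $\Gamma=\{1\}$. If $d=1$, every cone has $a=0$, and every blow-down of $Q$ is a nonzero real multiple of $x(\lambda)^2$.*

*Proof.* Let $c_i^2=r_i^2\operatorname{av}_{B(p,r_i)}|\nabla Q|^2$. The mean value inequality gives $c_i\to\infty$. Along any cone, $Q/c_i$ subconverges locally uniformly to a nonconstant polynomial $\hat Q$ of degree at most $d+1$, with $\hat Q(a)=0$. If $d=0$, then $\hat Q$ cannot be even, so $\Gamma$ is trivial. In both cases $\hat Q$ is homogeneous of degree $d+1$ modulo constants.

For fixed $\lambda$, the limit of the equation $(D_0-\lambda D_1)Q(\lambda)=0$ says that the differential of $\hat Q(\lambda)$ is proportional to that of $x(\lambda)$. Therefore
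$$\hat Q=c(\lambda)\big(x(\lambda)^{d+1}-a(\lambda)^{d+1}\big).$$
This is a polynomial of degree at most $\ell$ in $\lambda$ for every $x$, so $c$ is constant. It is nonzero and real.

Suppose that $d=1$ and $a\ne0$. For small $r$, Theorem 6.1 gives $\int_{B(p,r)}|\nabla\hat Q|^2d\mu\asymp c^2|a|^2\rho(p,r)^3$. A tangent cone at the base point is again an asymptotic cone of $M$. Along a diagonal sequence converging to it, the blow-down of $Q$ has energy $O(\rho(p,R)^3)$ on $B(p,R)$. Its Euclidean gradient is then a nonzero constant. This is impossible, because every cone has $\Gamma=\{\pm1\}$. Thus $a=0$.

Every blow-down of $Q$ therefore vanishes only at the base point. By compactness, $|Q|\ge c'c_i$ on $B(p,r_{i+1})\setminus B(p,r_i)$ for large $i$. So $Q$ is proper. ∎

## 8. Proofs of the main results

**Proof of Theorem A.** Compact manifolds are tori or K3 surfaces and belong to (P). For noncompact parabolic $M$, use Proposition 3.2 and [SZ], noting that ALE and ALF spaces are nonparabolic. Euclidean volume growth gives (E) by [CN, BKN]. In the remaining case §7 applies. If $d=1$, Lemma 7.3 gives (D).

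If $d=0$, write $Q=x(\lambda)$ for a proper map $x:M\to\mathbb R^3$. The equations (1) become
$$I_1\nabla x_1=I_2\nabla x_2=I_3\nabla x_3=:-K .$$
Thus $\iota_K\omega_\alpha=dx_\alpha$, and $K$ is a nonzero tri-Hamiltonian Killing field.

A component of a regular fibre of $x$ is compact, so it is a periodic orbit of $K$. After one period, the flow fixes a point and the nonzero vector $K$ at that point. Its differential commutes with the $I_\alpha$, so it is the identity. Hence $K$ generates a circle action. By [Sw, Theorem 3.1], a complete hyperkähler four-manifold with a tri-Hamiltonian circle action has the form stated in (A). ∎

**Proof of Corollary B.** Cases (A) and (D) have hidden symmetries by Theorem A. For an ALE space asymptotic to $\mathbb C^2/\Gamma$, the homogeneous $\Gamma$-invariant polynomials extend to sections of the bundles $\mathcal O(\ell)$ on twistor space [Kr].

Now let $M$ be parabolic, and let $(\phi_i)$ solve (1) for some choice of the triple. It suffices to show that $\phi_0$ is constant, since then $(\phi_1,\dots,\phi_\ell)$ also solves (1) and we can induct. The function $\phi_0$ is holomorphic, so this is clear if $M$ is compact.

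Otherwise $M$ has an elliptic fibration for some complex structure. This is clear for $\mathbb R^2\times T^2$ and $\mathbb R\times T^3$, and it is proved for the other types in [ChCh, CV, CJL]. The existence of a hidden symmetry is independent of the triple, so take this structure to be $I_1$.

Near a smooth fibre $C$, let $z$ be a coordinate on the base. Then $\phi_0=F(z)$, and $\omega_2+i\omega_3=dz\wedge\vartheta$, where $\vartheta|_C$ is a holomorphic one-form. By (1), $\bar\partial\phi_1$ is a nonzero constant multiple of $F'(z)\,I_2dz$, where $\phi_1=0$ if $\ell=0$. In a unitary coframe one sees that $I_2dz\wedge\vartheta|_C$ is a nonzero constant multiple of the area form. Since $\int_C\bar\partial\phi_1\wedge\vartheta=0$, we get $F'=0$. So $\phi_0$ is constant. ∎

**Proof of Corollary C.** A Gibbons–Hawking space of infinite energy has infinitely many centres. The preimage of the exterior of a ball in $\mathbb R^3$ is simply connected, because the circle fibre contracts at a centre.

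Otherwise $M$ is of type (D). The normalised quartics $\pm x(\lambda)^2$ form two disjoint copies of $\mathbb{RP}^2$ in $S^4$. By Lemma 7.3, outside a compact set $Q/|Q|$ takes values in a tubular neighbourhood of their union. Approximate a noncontractible loop in $(\mathbb R^3\setminus0)/\pm1$ by loops in the blow-down sequence. These loops go to infinity, and their images are noncontractible in the tubular neighbourhood. So $M$ is not simply connected at infinity. ∎

**Proof of Corollary D.** The universal cover $M$ is hyperkähler and nonflat. If the deck group $\Pi$ is infinite, then $M$ has infinite energy, so it is of type (A) or (D).

In case (D), choose $\gamma_j\in\Pi$ with $R_j=d(p,\gamma_jp)\to\infty$. After blowing down at the scales $R_j$, the $\gamma_j$ subconverge to an isometry of the cone that moves the base point. This is impossible, since the base point is the only non-manifold point.

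In case (A), isometries preserve the orientation and rotate the triple, so they preserve $\mathcal S$. By Lemma 7.2, $\mathcal S=\mathbb HK$. The Killing field $K$ is not a gradient, since otherwise it would be parallel and $M$ would be flat. So the gradients in $\mathcal S$ are spanned by the $\nabla x_\alpha$, which are orthogonal and of equal length.

Hence $\Pi$ acts on $\mathbb R^3$ by similarities, and $x$ is equivariant. The action is proper because $x$ is proper, so it is isometric. It preserves the nonempty set $\Sigma$ of critical values of $x$. By Bieberbach's theorem, it contains an element $\gamma$ of infinite order. For $a\in\Sigma$, the points $\gamma^na$ are distinct and satisfy $|\gamma^na|\le Cn$. This contradicts $\sum_\Sigma(1+|a|)^{-1}<\infty$. ∎
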